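\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,hmargin=1.3in,vmargin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\err}{err}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\begin{document}

\title[Kernels of amenable locally compact groups]{Third cohomology and kernels of amenable locally compact groups on the hyperfinite factor}
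\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homomorphism from a locally compact group $G$ to the outer automorphism group of a factor, with a Borel lift, has an obstruction class in $\mathrm H^3(G,\T)$. For countable amenable groups, Connes, Jones and Ocneanu proved that this class determines an injective homomorphism to $\Out(R)$ up to conjugacy, where $R$ is the hyperfinite $\mathrm{II}_1$ factor. We extend their theorem to all amenable second countable locally compact groups. Injectivity has to be replaced by strict outerness, which is the same condition for discrete groups. No Rokhlin property is assumed. For a compact Lie group $G$ the conjugacy classes form a group isomorphic to $\mathrm H^4(BG,\Z)$.
\end{abstract}

\maketitle

\section{Introduction}

A $G$-kernel on a factor $M$ is an action of a group $G$ up to inner automorphisms, that is, a homomorphism $\kappa:G\to\Out(M)$. For locally compact $G$ one requires a Borel lift $\alpha:G\to\Aut(M)$. Then $\alpha_g\alpha_h$ differs from $\alpha_{gh}$ by conjugation with a unitary $u(g,h)$, and these unitaries satisfy the 2-cocycle identity up to a scalar $\omega(g,h,k)$. The class $\Ob(\kappa)=[\omega]\in\mathrm H^3(G,\T)$ is the obstruction, or anomaly, of $\kappa$ \cite{Su}.

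For discrete amenable groups and the hyperfinite $\mathrm{II}_1$ factor, an injective kernel is determined up to conjugacy by its obstruction. This is due to Connes for cyclic groups \cite{Co75,Co77}, to Jones for finite groups \cite{Jo} and to Ocneanu in general \cite{Oc}. Kernels of connected groups with nonzero obstruction also occur naturally. Wassermann observed that they arise from positive energy representations of loop groups, and Bischoff and Karmakar computed the obstructions of the kernels of tori which come from lattice conformal nets \cite{BK}. One would therefore like to know whether the obstruction remains a complete invariant beyond discrete groups.

The uniqueness theorems known to us for nondiscrete groups concern actions, for which the obstruction vanishes. Masuda and Tomatsu proved that a compact group has only one minimal action on the hyperfinite $\mathrm{II}_1$ factor \cite{MT07}. They also classified flows with the Rokhlin property \cite{MT16}, and Shimada treated abelian groups with that property \cite{Sh}. We understand that Houdayer and Marrakchi have recently derived the Rokhlin property of flows from outerness assumptions. A kernel with nonzero obstruction has no crossed product and no dual action, so the usual duality arguments are not available. As far as we know, the question was open even for the circle and for $SU(2)$.

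We settle it for every amenable second countable locally compact group $G$: \emph{two strictly outer $G$-kernels on the hyperfinite $\mathrm{II}_1$ factor are conjugate if and only if they have the same obstruction} (cf.\ Theorem \ref{main}). Strict outerness is a condition on a bimodule. For discrete groups it means injectivity, and for actions it means $M'\cap(M\rtimes G)=\mathbb C$. In general it cannot be weakened to injectivity (cf.\ Example \ref{dual}). The proof covers actions as well, but we claim no priority in that case. We determine the range of the invariant only for compact $G$, where it is all of $\mathrm H^3(G,\T)$ (cf.\ Theorem \ref{compact}).

The main step is to produce central sequences on which $G$ acts by a prescribed representation. We start from the maximally entangled state between an almost central matrix subalgebra of $M$ and an auxiliary copy of it. Strict outerness implies that $g$ can be recovered, with small error, from the translate of this state by $\alpha_g$. A F\o lner average of the translates then carries an almost central and almost equivariant position observable. The other tools are borrowed. The passage from states to vectors by the Powers--St\o rmer inequality follows Connes \cite{Co76}, the use of random sums to pass from vectors to operators follows Haagerup \cite{Ha}, and the final intertwining is of the type introduced by Evans and Kishimoto \cite{EK}.

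Section \ref{prelim} fixes the terminology. The central sequences are constructed in Section \ref{central}. In Section \ref{rokhlin} a central limit argument turns them into a free measure preserving action of $G$ which asymptotically commutes with $M$. Section \ref{perturb} contains the classification, and Section \ref{cpt} gives explicit models for compact groups. The Appendix supplies a back-and-forth lemma for Polish group actions.

\section{Preliminaries and notations}\label{prelim}

Throughout, $G$ is a second countable locally compact group with identity $e$ and left Haar measure $dg$, and $\nu$ is a probability measure equivalent to $dg$. We write $\mathrm H^3(G,\T)$ for the cohomology defined by Borel cochains \cite{Mo}.

The letter $M$ denotes the hyperfinite $\mathrm{II}_1$ factor. All normalized traces are written $\tau$. We fix an increasing sequence of matrix subfactors $M_n\subseteq M$ with dense union, and let $E_n:M\to M_n$ be the trace preserving expectations. The group $\Aut(M)$ is Polish for pointwise $\|\cdot\|_2$-convergence, and the inner automorphisms are dense in it. A bounded sequence $(x_n)$ in $M$ is \emph{central} if $\|[x_n,a]\|_2\to0$ for all $a\in M$. Since $M$ is a factor, such a sequence satisfies
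\begin{equation}\label{indep}
\tau(ax_n)-\tau(a)\tau(x_n)\longrightarrow0\qquad(a\in M).
\end{equation}

A \emph{factor system} with cocycle $\omega:G^3\to\T$ is a pair of Borel maps $\alpha:G\to\Aut(M)$ and $u:G^2\to U(M)$ such that
\begin{equation}\label{fs}
\begin{gathered}
\alpha_g\alpha_h=\Ad u(g,h)\circ\alpha_{gh},\\
\alpha_g(u(h,k))\,u(g,hk)=\omega(g,h,k)\,u(g,h)\,u(gh,k).
\end{gathered}
\end{equation}
Every Borel lift of a $G$-kernel $\kappa$ is part of a factor system, and $\Ob(\kappa):=[\omega]$ does not depend on the choices \cite{Su}. Multiplying $u$ by a scalar cochain, we can make $\omega$ any given representative of its class. Two kernels are \emph{conjugate} if they differ by conjugation with a single element of $\Out(M)$. Since $M\vt M\cong M$, the tensor product of two kernels is again a kernel on $M$, and obstructions multiply.

\begin{definition}\label{so}
Let $\alpha$ be a Borel lift of $\kappa$, and let $\mathcal H_\alpha$ be the Hilbert space $L^2(G,L^2(M))$ with the $M$-bimodule structure
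\[
(a\zeta b)(g):=\alpha_g^{-1}(a)\,\zeta(g)\,b .
\]
We call $\kappa$ \emph{strictly outer} if every bounded bimodule endomorphism of $\mathcal H_\alpha$ is multiplication by a function in $L^\infty(G)$.
\end{definition}

A change of lift changes $\mathcal H_\alpha$ by a decomposable unitary. So the condition depends only on $\kappa$, and it is invariant under conjugacy. For discrete $G$ it says that the irreducible summands of $\mathcal H_\alpha$ are pairwise inequivalent, that is, that $\kappa$ is injective. For a continuous action it is equivalent to $M'\cap(M\rtimes G)=\mathbb C$, and for compact $G$ to minimality of the action \cite{Va}.

\begin{example}\label{dual}
Let $M=L^\infty(Y)\rtimes\Z$ for a Bernoulli shift on $Y$, and consider the dual action of $\T$. A unitary implementing one of these automorphisms commutes with $L^\infty(Y)$, hence lies in it and is an eigenfunction of the shift. So the associated kernel is injective. It is not strictly outer, because $M\rtimes\T\cong L^\infty(Y)\vt B(\ell^2\Z)$ is not a factor. It is therefore not conjugate to the kernel of a minimal action, although both obstructions vanish.
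\end{example}

\begin{lemma}\label{tensor}
If $\kappa$ is strictly outer and $\kappa'$ is any $G$-kernel, then $\kappa\otimes\kappa'$ is strictly outer.
\end{lemma}

\begin{proof}
By the bicommutant theorem, $L^\infty(G)$ lies in the von Neumann algebra generated by the left and right actions of the first tensor factor. A bimodule endomorphism is therefore decomposable over $G$. Almost all of its fibres are endomorphisms of irreducible bimodules, hence scalars.
\end{proof}

Finally, let $\pi$ be a continuous orthogonal representation of $G$ on a separable real Hilbert space $V$. The \emph{Gaussian space} $X_\pi$ is a standard probability space with a measure preserving action of $G$. The algebra $L^\infty(X_\pi)$ is generated by unitaries $\chi(\xi)$, $\xi\in V$, with
\[
\chi(\xi+\xi')=\chi(\xi)\chi(\xi'),\qquad \int\chi(\xi)=e^{-|\xi|^2/2},\qquad \chi(\xi)\circ g^{-1}=\chi(\pi_g\xi).
\]
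If $\pi$ is the infinite multiple of the real regular representation, then the action on $X_\pi$ is essentially free (cf.\ \cite[Proposition 1.2]{AEG}).

\section{On equivariant central sequences}\label{central}

In this section $(\alpha,u)$ is a factor system of a strictly outer kernel, and $(V,\pi)$ is an orthogonal representation as above.

For a matrix subfactor $D\subseteq M$ we put $M_D:=M\otimes D^{\op}$. Automorphisms of $M$ act on the first leg, and $E_M:=\id\otimes\tau$ is the expectation onto $M$. The algebra $M_D$ acts on $L^2(M)$ by left and right multiplication, and the vector $1$ defines the state $a\otimes b^{\op}\mapsto\tau(ab)$. Let $\rho$ be the density of this state with respect to $\tau$, and put
\[
\rho_g:=\alpha_g(\rho).
\]
Then $\rho\in D\otimes D^{\op}$ and $E_M(\rho_g)=1$. For $b\in M$ the Cauchy--Schwarz inequality bounds both $\|b\rho\|_1$ and $\|\rho b\|_1$ by $\|b\|_2$. Hence, if $D$ commutes with $M_n$,
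\begin{equation}\label{comm}
\|[a,\rho]\|_1\le2\|a-E_n(a)\|_2\qquad(a\in M).
\end{equation}
It is important that the right-hand side does not depend on $D$.

The next lemma is the only place where strict outerness enters the construction.

\begin{lemma}\label{read}
Let $m\in L^1(G)$ be a probability density, $\mathcal P$ a finite Borel partition of $G$, $n\in\mathbb N$ and $\varepsilon>0$. Then there are a matrix subfactor $D$ commuting with $M_n$ and projections $p_A\in M_D$, $A\in\mathcal P$, with sum $1$, such that
\[
\sum_{A\in\mathcal P}\int_A m(g)\,\tau\bigl(\rho_g(1-p_A)\bigr)\,dg\le\varepsilon .
\]
\end{lemma}

\begin{proof}
Put $D_l:=M_l\cap M_n'$ for $l\ge n$, and let $\mathcal B$ be the union of the images of the algebras $M_{D_l}$ in $B(\mathcal H_\alpha)$. The commutant $\mathcal B'$ contains the right action of the matrix algebra $M_n$. The elements of $\mathcal B'$ which commute with this action are bimodule endomorphisms. Hence $\mathcal B'$ is generated by $M_n^{\op}$ and $L^\infty(G)$, and therefore $L^\infty(G)\subseteq\mathcal B''$.

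Write $\mathcal P=\{A_1,\dots,A_r\}$ and $f:=\sum_j j1_{A_j}$, and let $\zeta(g):=m(g)^{1/2}1$. By Kaplansky's density theorem there are $D=D_l$ and a self-adjoint $z\in M_D$ with
\[
\int m(g)\,\tau\bigl(\rho_g(z-f(g))^2\bigr)\,dg=\|(z-f)\zeta\|^2\le\varepsilon/4 .
\]
Divide $\mathbb R$ into $r$ intervals at the points $\frac32,\dots,r-\frac12$, and let $p_{A_j}$ be the spectral projection of $z$ for the $j$-th interval. The claim follows from $1-p_{A_j}\le4(z-j)^2$.
\end{proof}

Given such data, choose points $g_A\in A$ and define
\[
c:=\int m(g)\rho_g\,dg,\qquad
\eta(\xi):=\sum_A p_Ac^{1/2}\otimes\pi_{g_A}^{-1}\xi\ \in\ L^2(M_D)\otimes_{\mathbb R}V .
\]
The map $\eta$ is a real linear isometry. For $\xi\in V$, $\theta\in\Aut(M)$ and $s\in G$ we put
\begin{align*}
\err(\xi)^2&:=\int m(g)\sum_A\tau(\rho_gp_A)\,|\pi_{g_A}^{-1}\xi-\pi_g^{-1}\xi|^2\,dg,\\
\delta(\theta,s)&:=\int\|m(g)\theta(\rho_g)-m(sg)\rho_{sg}\|_1\,dg .
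\end{align*}

\begin{lemma}\label{estimate}
For every unit vector $\xi\in V$ we have
\[
\|\theta(\eta(\xi))-\eta(\pi_s\xi)\|\le3\,\delta(\theta,s)^{1/2}+\err(\xi)+\err(\pi_s\xi).
\]
\end{lemma}

\begin{proof}
Write $\delta=\delta(\theta,s)$. For $Y=\sum_l y_l\otimes\xi_l$ with $y_l\in M_D$ and orthonormal $\xi_l\in V$, put $Y^*Y:=\sum_l y_l^*y_l$. For positive $b\in M_D$ put $\|Y\|_b:=\tau(b\,Y^*Y)^{1/2}=\|Yb^{1/2}\|$. Let
\[
Z(\xi):=\sum_Ap_A\otimes\pi_{g_A}^{-1}\xi,\qquad Y_g(\xi):=Z(\xi)-1\otimes\pi_g^{-1}\xi .
\]
Then $Z(\xi)^*Z(\xi)=1$, $Y_g(\xi)^*Y_g(\xi)\le4$ and $\int m(g)\|Y_g(\xi)\|_{\rho_g}^2\,dg=\err(\xi)^2$.

Since $c=\int m(sg)\rho_{sg}\,dg$, we have $\|\theta(c)-c\|_1\le\delta$. The Powers--St\o rmer inequality $\|a^{1/2}-b^{1/2}\|_2^2\le\|a-b\|_1$ gives
\[
\|\theta(\eta(\xi))-\eta(\pi_s\xi)\|\le\delta^{1/2}+\|\theta(Z(\xi))-Z(\pi_s\xi)\|_c .
\]
For every $g$ we have $\theta(Z(\xi))-Z(\pi_s\xi)=\theta(Y_g(\xi))-Y_{sg}(\pi_s\xi)$. By Minkowski's inequality the last norm is at most
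\[
\Bigl(\int m(sg)\,\|\theta(Y_g(\xi))\|_{\rho_{sg}}^2\,dg\Bigr)^{1/2}+\err(\pi_s\xi).
\]
Replacing $m(sg)\rho_{sg}$ by $m(g)\theta(\rho_g)$ changes the integral by at most $4\delta$ and turns it into $\err(\xi)^2$.
\end{proof}

We now exchange the auxiliary legs $D^{\op}$ and $V$ for random signs. Let $\Omega:=\{\pm1\}^{\mathbb N}$ carry the uniform product measure, and put
\[
\cM:=L^\infty(\Omega)\vt M .
\]
Automorphisms of $M$ are extended to $\cM$ by the identity on $L^\infty(\Omega)$.

\begin{proposition}\label{vectors}
Suppose that $G$ is amenable. Then there are real linear maps $T_n$ from $V$ to the self-adjoint part of $\cM$, each depending on finitely many signs and having mean zero over $\Omega$, such that the following hold for all $\xi\in V$ and $a\in M$:
\begin{itemize}
\item[(a)] $\|T_n(\xi)\|_2\le|\xi|$, $\ \|T_n(\xi)\|_4\le2|\xi|$ and $\|T_n(\xi)\|_2\to|\xi|$.
\item[(b)] $\|[T_n(\xi),a]\|_2\to0$.
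\item[(c)] $\int\|\alpha_s(T_n(\xi))-T_n(\pi_s\xi)\|_2^2\,d\nu(s)\to0$.
\end{itemize}
\end{proposition}

\begin{proof}
By separability it suffices to find one map $T$ which satisfies the two bounds in (a), and the three limit conditions up to a prescribed error, for finitely many unit vectors $\xi$ and unitaries $a$.

\emph{Step 1.} Put $u'(s,g):=\alpha_{sg}^{-1}(u(s,g))$, so that $\alpha_s\alpha_g=\alpha_{sg}\circ\Ad u'(s,g)$. If $D$ commutes with $M_n$, then \eqref{comm} gives
\begin{align*}
\delta(\alpha_s,s)&\le\|m(s\,\cdot)-m\|_1+2\int m(g)\,\|u'(s,g)-E_n(u'(s,g))\|_2\,dg,\\
\delta(\Ad a,e)&\le2\int m(g)\,\|\alpha_g^{-1}(a)-E_n(\alpha_g^{-1}(a))\|_2\,dg .
\end{align*}
By Reiter's condition we may choose $m$ so that $\int\|m(s\,\cdot)-m\|_1\,d\nu(s)$ is as small as we wish. By dominated convergence we may then choose $n$ so that $\int\delta(\alpha_s,s)\,d\nu(s)$ and the numbers $\delta(\Ad a,e)$ are small, uniformly in $D$. We fix $m$ and $n$.

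Choose finite partitions $\mathcal P_i$ of $G$, with points $g_A\in A$, such that for each $g$ the point chosen in the member containing $g$ tends to $g$. Apply Lemma \ref{read} to $\mathcal P_i$ with $\varepsilon_i\to0$. For every unit vector $\xi$,
\[
\err(\xi)^2\le4\varepsilon_i+\sum_{A\in\mathcal P_i}\int_Am(g)\,|\pi_{g_A}^{-1}\xi-\pi_g^{-1}\xi|^2\,dg\longrightarrow0,
\]
and $\err(\xi)\le2$. By Lemma \ref{estimate} and dominated convergence, the quantities
\begin{equation}\label{errors}
\|a\eta(\xi)a^*-\eta(\xi)\|\qquad\text{and}\qquad\int\|\alpha_s(\eta(\xi))-\eta(\pi_s\xi)\|^2\,d\nu(s)
\end{equation}
are small for all large $i$.

\emph{Step 2.} We modify $\eta$ so that it becomes self-adjoint and bounded over $M$. Put
\[
c':=\sum_A\int_Am(g)\,p_A\rho_gp_A\,dg .
\]
This element commutes with every $p_A$, and $\tau(c')\le1$. From $\|\rho_g-p\rho_gp\|_1\le2\tau(\rho_g(1-p))^{1/2}$ we obtain $\|c-c'\|_1\le2\varepsilon_i^{1/2}$. Let $q\in M$ be the spectral projection of $E_M(c')$ for $[0,2]$. Since $E_M(c)=1$,
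\[
\tau((1-q)c')\le2\|E_M(c')-1\|_1\le4\varepsilon_i^{1/2}.
\]
Let $(\xi_l)$ be an orthonormal basis of $V$, and put
\[
y_l(\xi):=\sum_A\langle\pi_{g_A}^{-1}\xi,\xi_l\rangle\,p_A(c')^{1/2},\qquad
\eta'(\xi):=\sum_l q\,y_l(\xi)\,q\otimes\xi_l .
\]
The $y_l(\xi)$ are self-adjoint, and $\sum_ly_l(\xi)^2=|\xi|^2c'$. Hence $\|\eta'(\xi)\|\le|\xi|$ and
\[
\|\eta'(\xi)-\eta(\xi)\|\le\bigl(\|c-c'\|_1^{1/2}+2\tau((1-q)c')^{1/2}\bigr)|\xi|\le6\varepsilon_i^{1/4}|\xi| .
\]
So for large $i$ the map $\eta'$ is almost isometric, and the quantities \eqref{errors} are small for $\eta'$ as well. We fix such an $i$.

\emph{Step 3.} Let $(b_j)$ be an orthonormal basis of $L^2(D^{\op})$ consisting of self-adjoint elements, and write $\eta'(\xi)=\sum_{j,l}a_{jl}(\xi)\otimes b_j\otimes\xi_l$. The $a_{jl}(\xi)\in M$ are self-adjoint, and
\[
\sum_{j,l}a_{jl}(\xi)^2=E_M\Bigl(\sum_l(q\,y_l(\xi)\,q)^2\Bigr)\le|\xi|^2qE_M(c')q\le2|\xi|^2 .
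\]
Choose distinct coordinate functions $\epsilon_{jl}$ on $\Omega$, and put
\[
T(\xi):=\sum_j\sum_{l\le L}\epsilon_{jl}\otimes a_{jl}(\xi).
\]
The signs are orthonormal. Hence the errors in (b) and (c) are bounded by the quantities \eqref{errors} for $\eta'$, and $\|T(\xi)\|_2$ increases to $\|\eta'(\xi)\|$ as $L\to\infty$. In the expansion of $\tau(T(\xi)^4)$ only paired signs contribute. Using $|\tau(abab)|\le\tau(a^2b^2)$ for self-adjoint $a,b$, we find
\[
\tau(T(\xi)^4)\le3\,\tau\Bigl(\bigl(\textstyle\sum_{j,l}a_{jl}(\xi)^2\bigr)^2\Bigr)\le12|\xi|^4 .
\]
So $T$ has the required properties when $L$ is large.
\end{proof}

\section{The Rokhlin property}\label{rokhlin}

Fix a free ultrafilter $\cU$ on $\mathbb N$. For a tracial von Neumann algebra $B$ we write $B^\cU$ for the tracial ultrapower and $B(G):=L^\infty(G,\nu)\vt B$. There is a natural inclusion $B^\cU(G)\subseteq B(G)^\cU$. A Borel lift $\alpha$ defines a trace preserving homomorphism $\alpha:\cM\to\cM(G)$, sending $x$ to $g\mapsto\alpha_g(x)$, and hence a homomorphism $\alpha^\cU:\cM^\cU\to\cM(G)^\cU$.

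Let $(X,\mu)$ be a standard probability space with a measure preserving action of $G$. On $P:=L^\infty(X)\vt M$ we extend $\alpha_g$ by
\[
\alpha_g(F)(x):=\alpha_g(F(g^{-1}x)).
\]
In the same way this gives a homomorphism $\alpha:P\to P(G)$.

\begin{definition}\label{defR}
A factor system $(\alpha,u)$ has the \emph{Rokhlin property} if, for some essentially free $X$, there is a trace preserving $*$-homomorphism $J:P\to\cM^\cU$ which extends the inclusion of $M$ and satisfies $\alpha^\cU\circ J=(\id\otimes J)\circ\alpha$.
\end{definition}

The commutative leg $L^\infty(\Omega)$ is only a convenience. It will disappear in Lemma \ref{transfer}.

\begin{theorem}\label{R}
If $G$ is amenable, then every factor system of a strictly outer $G$-kernel has the Rokhlin property.
\end{theorem}

\begin{proof}
Let $\pi$ be the infinite multiple of the real regular representation, and take the maps $T_n$ of Proposition \ref{vectors}. Given $N$ and indices $n_1<\dots<n_N$, relabel the coordinates of $\Omega$ so that the $T_{n_j}$ use disjoint sets of signs, and put
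\[
S_N(\xi):=N^{-1/2}\sum_{j=1}^NT_{n_j}(\xi),\qquad W_N(\xi):=\exp(iS_N(\xi)).
\]
We use the following consequences of Duhamel's formula, for self-adjoint $A,B$:
\begin{gather*}
\|e^{iA}-e^{iB}\|_2\le\|A-B\|_2,\qquad\|[e^{iA},b]\|_2\le\|[A,b]\|_2,\\
\|e^{i(A+B)}-e^{iA}e^{iB}\|_2\le\|[A,B]\|_2 .
\end{gather*}
The summands of $S_N(\xi)$ are orthogonal, so $\|S_N(\xi)\|_2\le|\xi|$ and
\begin{equation}\label{lip}
\|W_N(\xi)-W_N(\xi')\|_2\le|\xi-\xi'| .
\end{equation}

Fix $\xi_1,\dots,\xi_r\in V$ with sum $\xi$, and put
\[
\varphi_n(t):=\tau\bigl(e^{itT_n(\xi_1)}\cdots e^{itT_n(\xi_r)}\bigr).
\]
We have $\varphi_n(0)=1$ and $\varphi_n'(0)=0$, and the trace property gives $\varphi_n''(0)=-\|T_n(\xi)\|_2^2$. By H\"older's inequality and the $L^4$-bound, $|\varphi_n'''|\le(2\sum_k|\xi_k|)^3$. Therefore
\begin{equation}\label{clt}
\prod_{j=1}^N\varphi_{n_j}(N^{-1/2})\longrightarrow e^{-|\xi|^2/2}\qquad\text{as }N,n_1\to\infty .
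\end{equation}

For fixed $N$, the number $\tau(W_N(\xi_1)\cdots W_N(\xi_r))$ is arbitrarily close to this product if each $n_j$ is large enough in terms of the preceding indices. To see this, let $A$ be the sum of the first $j-1$ terms of $S_N$, and let $B$ be the $j$-th term. By Proposition \ref{vectors}(b) and the inequalities above,
\[
\Bigl\|\prod_ke^{i(A+B)(\xi_k)}-\prod_ke^{iA(\xi_k)}\prod_ke^{iB(\xi_k)}\Bigr\|_2\longrightarrow0\qquad\text{as }n_j\to\infty .
\]
The last two products depend on disjoint sets of signs, so in computing the trace each may be replaced by its average over $\Omega$. The average of the second is a central sequence in $M$. By \eqref{indep} the trace factorizes asymptotically, and the assertion follows by induction on $j$.

We now choose the indices, for each $N$, so as to treat the first $N$ conditions from a countable dense family up to an error $1/N$. Using \eqref{lip}, \eqref{clt} and Proposition \ref{vectors}(b),(c), we obtain for all vectors and all $a\in M$
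\begin{gather*}
\tau\bigl(W_N(\xi_1)\cdots W_N(\xi_r)\bigr)\to e^{-|\xi_1+\dots+\xi_r|^2/2},\qquad\|[W_N(\xi),a]\|_2\to0,\\
\int\|\alpha_s(W_N(\xi))-W_N(\pi_s\xi)\|_2^2\,d\nu(s)\to0 .
\end{gather*}
Let $W(\xi)\in M'\cap\cM^\cU$ be the class of $(W_N(\xi))_N$. The unitary $W(\xi)W(\xi')W(-\xi-\xi')$ has trace $1$, so it equals $1$. Thus $W$ is a representation of the additive group $V$, and $\tau(W(\xi))=e^{-|\xi|^2/2}$. Hence $\chi(\xi)\mapsto W(\xi)$ extends to a trace preserving embedding of $L^\infty(X_\pi)$ into $M'\cap\cM^\cU$. Since $M$ is a factor, this extends to a trace preserving homomorphism $J:L^\infty(X_\pi)\vt M\to\cM^\cU$.

The element $\alpha^\cU(W(\xi))$ is represented by the functions $s\mapsto W_N(\pi_s\xi)$. Approximating $s\mapsto\pi_s\xi$ by step functions and using \eqref{lip}, we see that it is the element $s\mapsto W(\pi_s\xi)$ of $\cM^\cU(G)$. So the identity of Definition \ref{defR} holds on the $\chi(\xi)$. It holds trivially on $M$, and hence on $P$.
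\end{proof}

Two lemmas put the Rokhlin property in a usable form. The first says that a free action of an amenable group is approximately the translation action of $G$ on itself. It is a standard consequence of \cite{CFW}.

\begin{lemma}\label{tower}
Let $G$ be amenable and $X$ essentially free. For every $\varepsilon>0$ there is a Borel map $t:X\to G$ with
\[
(\nu\times\mu)\{(g,x):t(gx)\neq g\,t(x)\}<\varepsilon .
\]
\end{lemma}

\begin{proof}
We discard invariant null sets freely, so the action may be assumed free. There is a Borel set $Y\subseteq X$ meeting every orbit in a nonempty countable set \cite{FHM}, and a Borel map $r:X\to Y$ with $r(x)\in Gx$. Give $Y$ the measure class whose null sets are the sets with null saturation. The orbit relation restricted to $Y$ is amenable because $G$ is \cite{Zi}. By the Connes--Feldman--Weiss theorem \cite{CFW} it is an increasing union of Borel equivalence relations $\mathcal R_n$ with finite classes.

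Let $r_n(x)$ be the least element of the $\mathcal R_n$-class of $r(x)$ for a fixed Borel linear order, and define $t_n(x)$ by $x=t_n(x)r_n(x)$. For all $g$ and $x$ we eventually have $r_n(gx)=r_n(x)$, and then $t_n(gx)=g\,t_n(x)$. Take $t=t_n$ for large $n$.
\end{proof}

The second lemma transfers approximate solutions from $P$ to $M$. Fix a finite set $F\subseteq M$, a second factor system $(\beta,v)$ and a Borel map $w:G\to U(M)$. Let $B$ be one of the algebras $M$, $\cM$, $P$. For a unitary $W\in B(G)$ and a unitary $y\in B$ define
\begin{align*}
\Delta_1(W)&:=\sum_{a\in F}\int\|W_g\alpha_g(a)W_g^*-\beta_g(a)\|_2^2\,d\nu(g)\\
&\qquad+\iint\|W_g\alpha_g(W_h)u(g,h)-v(g,h)W_{gh}\|_2^2\,d\nu(g)\,d\nu(h),\\
\Delta_0(y)&:=\sum_{a\in F}\|[y,a]\|_2^2+\int\|\alpha_g(y)-yw_g\|_2^2\,d\nu(g).
\end{align*}

\begin{lemma}\label{transfer}
Let $(\alpha,u)$ have the Rokhlin property with respect to $X$. Then the infimum of $\Delta_1$ for $B=M$ is at most its infimum for $B=P$. The same holds for $\Delta_0$.
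\end{lemma}

\begin{proof}
Let $W\in P(G)$ be unitary, and represent $(\id\otimes J)(W)\in\cM(G)^\cU$ by unitaries $W^{(n)}\in\cM(G)$. Consider the three $*$-homomorphisms $B(G)\to B(G\times G)$ which send $Q$ to the functions $Q_g$, $\alpha_g(Q_h)$ and $Q_{gh}$ of $(g,h)$. They are uniformly $\|\cdot\|_2$-continuous on bounded sets; for the third this holds because $\nu*\nu\ll\nu$. So they pass to the ultrapowers.

All three are intertwined by $\id\otimes J$. Indeed, by continuity it is enough to check this on elementary tensors, where it is immediate for the first and the third, and is Definition \ref{defR} for the second. Since $J$ fixes $M$ and preserves the trace, $\lim_\cU\Delta_1(W^{(n)})=\Delta_1(W)$.

Now $W^{(n)}$ is a function on $\Omega$ with values in the unitaries of $M(G)$, and $\Delta_1(W^{(n)})$ is the average of $\Delta_1$ over these values. So one of the values has $\Delta_1$ at most $\Delta_1(W^{(n)})$. For $\Delta_0$ one represents $J(y)$ by unitaries of $\cM$ and argues in the same way.
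\end{proof}

\section{On perturbations of factor systems}\label{perturb}

In this section $G$ is amenable and $\omega$ is a fixed Borel 3-cocycle. Let $\mathcal Z_\omega$ be the set of factor systems with cocycle $\omega$, two of them being identified if they agree almost everywhere. We give it the metrizable topology of convergence in measure on $G$ and on $G^2$.

Let $L^0$ be the Polish group of Borel maps $G\to U(M)$ modulo null sets, again with convergence in measure. The formulas
\begin{align*}
w\cdot(\alpha,u)&:=\bigl(\Ad w_g\circ\alpha_g,\ w_g\alpha_g(w_h)u(g,h)w_{gh}^*\bigr),\\
\theta\cdot(\alpha,u)&:=\bigl(\theta\alpha_g\theta^{-1},\ \theta(u(g,h))\bigr)
\end{align*}
define an action of the Polish group $\mathcal G:=L^0\rtimes\Aut(M)$ on $\mathcal Z_\omega$. Passing to almost everywhere convergent subsequences shows that the action is continuous.

\begin{proposition}\label{dense}
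If $(\alpha,u)\in\mathcal Z_\omega$ has the Rokhlin property, then its $L^0$-orbit is dense in $\mathcal Z_\omega$.
\end{proposition}

\begin{proof}
Let $(\beta,v)\in\mathcal Z_\omega$, let $F\subseteq M$ be finite and let $\varepsilon>0$. By Lemma \ref{transfer} it suffices to find a unitary $W\in P(G)$ with $\Delta_1(W)\le5\varepsilon$. Choose $t$ as in Lemma \ref{tower}.

A countable set of inner automorphisms is dense in $\Aut(M)$. So there are Borel maps $z^{(n)}:G\to U(M)$ such that $\gamma^{(n)}_k:=\Ad z^{(n)}_k\circ\alpha_k$ tends to $\beta_k$ for every $k$. Suppressing $n$, put
\[
w(g,k):=v(g,k)\,z_{gk}\,u(g,k)^*\,\alpha_g(z_k)^*,\qquad\theta_{g,k}:=\Ad w(g,k)\circ\alpha_g .
\]
The first identity of \eqref{fs} gives
\[
\theta_{g,k}=\Ad v(g,k)\circ\gamma_{gk}\gamma_k^{-1}\longrightarrow\Ad v(g,k)\circ\beta_{gk}\beta_k^{-1}=\beta_g
\]
for all $g,k$ as $n\to\infty$. Both identities of \eqref{fs} for $(\alpha,u)$ give
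\begin{align*}
w(g,hk)&\,\alpha_g(w(h,k))\,u(g,h)\\
&=\theta_{g,hk}(v(h,k))\,v(g,hk)\,z_{ghk}\,u(g,hk)^*\,\alpha_g(u(h,k))^*\,u(g,h)\,\alpha_{gh}(z_k)^*\\
&=\overline{\omega(g,h,k)}\ \theta_{g,hk}(v(h,k))\,v(g,hk)\,v(gh,k)^*\,w(gh,k).
\end{align*}
If $\theta_{g,hk}$ is replaced by $\beta_g$, the last line becomes $v(g,h)w(gh,k)$, because $(\beta,v)$ has the same cocycle $\omega$. Hence for all $g,h,k$
\begin{equation}\label{almost}
\|w(g,hk)\,\alpha_g(w(h,k))\,u(g,h)-v(g,h)\,w(gh,k)\|_2\longrightarrow0 .
\end{equation}

Define $W_g(x):=w(g,t(g^{-1}x))$. The first term of $\Delta_1(W)$ tends to $0$ by dominated convergence. For the second, put $k:=t(h^{-1}g^{-1}x)$. Then
\[
\alpha_g(W_h)(x)=\alpha_g(w(h,k)),\qquad W_{gh}(x)=w(gh,k),
\]
and $W_g(x)=w(g,hk)$ outside a set of triples $(g,h,x)$ of measure less than $\varepsilon$. By \eqref{almost} we get $\limsup_n\Delta_1(W)\le4\varepsilon$.
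\end{proof}

\begin{proposition}\label{local}
Let $z=(\alpha,u)\in\mathcal Z_\omega$ have the Rokhlin property, and let $w_n\in L^0$ satisfy $w_n\cdot z\to z$. Then there are $\gamma_n\in\mathcal G$ with $\gamma_n\to1$ and $\gamma_n\cdot z=w_n\cdot z$.
\end{proposition}

\begin{proof}
The convergence of the first components says that $\Ad w_n(g)\to\id$ in measure. In particular $[w_n(gh),u(g,h)]\to0$ in measure. The convergence of the second components then gives
\begin{equation}\label{cocycle}
\|w_n(g)\,\alpha_g(w_n(h))-w_n(gh)\|_2\longrightarrow0\quad\text{in measure on }G^2 .
\end{equation}

Let $F\subseteq M$ be finite, let $\varepsilon>0$, and choose $t$ as in Lemma \ref{tower}. For $k\in G$ define a unitary $y_{n,k}\in P$ by
\[
y_{n,k}(x):=w_n(t(x)k)^* .
\]
Let $(g,x,k)$ be distributed according to $\nu\times\mu\times\nu$, and put $h:=t(g^{-1}x)k$. The law of $(g,h)$ is absolutely continuous with respect to $\nu\times\nu$, and the law of $t(x)k$ is absolutely continuous with respect to $\nu$. We have $\alpha_g(y_{n,k})(x)=\alpha_g(w_n(h))^*$. With probability greater than $1-\varepsilon$ we also have $y_{n,k}(x)=w_n(gh)^*$. Forming $\Delta_0$ with $w=w_n$, we conclude from \eqref{cocycle} that
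\[
\limsup_n\int\Delta_0(y_{n,k})\,d\nu(k)\le4\varepsilon .
\]
By Lemma \ref{transfer}, for each $F$ the infimum of $\Delta_0$ over $U(M)$ tends to $0$ as $n\to\infty$. A diagonal choice gives a central sequence of unitaries $y_n\in M$ such that $b_n(g):=y_n^*\alpha_g(y_n)$ satisfies $w_nb_n^{-1}\to1$ in $L^0$.

By \eqref{fs} we have $b_n\cdot z=(\Ad y_n^*)\cdot z$, and $\Ad y_n^*\to\id$. So $\gamma_n:=(w_nb_n^{-1},\Ad y_n^*)$ has the required properties.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be an amenable second countable locally compact group. Two strictly outer $G$-kernels on the hyperfinite $\mathrm{II}_1$ factor are conjugate if and only if their obstructions in $\mathrm H^3(G,\T)$ coincide. More precisely, the factor systems in $\mathcal Z_\omega$ whose kernels are strictly outer lie in a single $\mathcal G$-orbit.
\end{theorem}

\begin{proof}
Conjugate kernels have the same obstruction. Conversely, suppose that $\Ob(\kappa)=\Ob(\kappa')$, and choose factor systems $z=(\alpha,u)$ and $z'=(\alpha',u')$ with the same cocycle $\omega$. Both have the Rokhlin property by Theorem \ref{R}.

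Let $\mathcal N$ be a neighbourhood of $1$ in $\mathcal G$. By Proposition \ref{local} there is an open neighbourhood $O$ of $z$ with $O\cap L^0\cdot z\subseteq\mathcal N\cdot z$. By Proposition \ref{dense} the left-hand side is dense in $O$. So the closure of $\mathcal N\cdot z$ is a neighbourhood of $z$. The same holds for $z'$, and both orbits are dense. Lemma \ref{baf} shows that $z'\in\mathcal G\cdot z$.

Thus there are $\theta\in\Aut(M)$ and $w\in L^0$ with $\alpha'_g=\Ad w_g\circ\theta\alpha_g\theta^{-1}$ for almost every $g$. The set of $g$ with $\kappa'(g)=[\theta]\kappa(g)[\theta]^{-1}$ is a subgroup of $G$ containing a conull set $C$. Since $CC^{-1}=G$, it is all of $G$.
\end{proof}

\begin{corollary}\label{absorb}
Let $\kappa$ be a strictly outer kernel of an amenable group $G$ on $M$.
\begin{itemize}
\item[(a)] A $G$-kernel $\kappa'$ on $M$ has trivial obstruction if and only if $\kappa\otimes\kappa'$ is conjugate to $\kappa$. In particular $\kappa$ absorbs every continuous action of $G$ on $M$, including the trivial one.
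\item[(b)] For a topological automorphism $\varphi$ of $G$, the kernel $\kappa\circ\varphi$ is conjugate to $\kappa$ if and only if $\varphi^*\Ob(\kappa)=\Ob(\kappa)$.
\end{itemize}
\end{corollary}

\begin{proof}
The kernel $\kappa\otimes\kappa'$ is strictly outer by Lemma \ref{tensor}, and so is $\kappa\circ\varphi$ because $\varphi$ preserves the Haar measure class. Now apply Theorem \ref{main}.
\end{proof}

\section{The case of a compact group}\label{cpt}

Let $G$ be compact and nontrivial, and fix a minimal action $\sigma$ of $G$ on $M$ (cf.\ \cite{MT07,Va}). We write down a representative of every conjugacy class. The formulas adapt the lattice models for anomalous symmetries of \cite{CGLW}.

\begin{proposition}\label{model}
For every Borel 3-cocycle $\omega$ on $G$ there is a $G$-kernel $\kappa_\omega$ on $M$ with obstruction $[\omega]$.
\end{proposition}

\begin{proof}
Let $Y:=G^{\Z}$ carry the product of the Haar measures, and realize $M$ as the crossed product $L^\infty(Y)\rtimes\Z$ by the shift. Let $U$ be the canonical unitary, normalized so that $Uf(y_0)U^*=f(y_1)$. Let
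\[
\hat\omega(g_0,g_1,g_2,g_3):=\omega(g_0^{-1}g_1,\,g_1^{-1}g_2,\,g_2^{-1}g_3)
\]
be the homogeneous cocycle. Diagonal left translation on $Y$ commutes with the shift, so we can define Borel families of automorphisms and unitaries by
\begin{gather*}
\alpha_g(f)(y):=f(g^{-1}y),\qquad\alpha_g(U):=\hat\omega(e,g,y_0,y_1)\,U,\\
u(g,h):=\hat\omega(e,g,gh,y_0)^{-1}\in L^\infty(Y).
\end{gather*}
The cocycle identity at $(e,g,gh,y_0,y_1)$ reads
\[
\frac{\hat\omega(g,gh,y_0,y_1)\,\hat\omega(e,g,y_0,y_1)}{\hat\omega(e,gh,y_0,y_1)}
=\frac{\hat\omega(e,g,gh,y_1)}{\hat\omega(e,g,gh,y_0)} .
\]
This is the first identity of \eqref{fs} evaluated on $U$. On $L^\infty(Y)$ that identity is clear. The cocycle identity at $(e,g,gh,ghk,y_0)$ is the second identity of \eqref{fs}.
\end{proof}

\begin{theorem}\label{compact}
Let $G$ be compact. The conjugacy classes of strictly outer $G$-kernels on the hyperfinite $\mathrm{II}_1$ factor form a group under the tensor product, and $\Ob$ is an isomorphism of this group onto $\mathrm H^3(G,\T)$. Its inverse is $[\omega]\mapsto\kappa_\omega\otimes\sigma$. Moreover:
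\begin{itemize}
\item[(a)] A strictly outer $G$-kernel lifts to a continuous action if and only if its obstruction vanishes.
\item[(b)] A strictly outer kernel of a closed subgroup $H\subseteq G$ extends to a strictly outer $G$-kernel if and only if its obstruction lies in the image of the restriction map $\mathrm H^3(G,\T)\to\mathrm H^3(H,\T)$.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{tensor} the kernel $\kappa_\omega\otimes\sigma$ is strictly outer, and its obstruction is $[\omega]$. So $\Ob$ is surjective. It is multiplicative, and it is injective by Theorem \ref{main}. A strictly outer kernel with trivial obstruction is conjugate to the kernel of $\sigma$, which proves (a).

The condition in (b) is clearly necessary. Conversely, let the given $H$-kernel have obstruction $[\omega|_H]$. The restriction of $\sigma$ to $H$ is minimal, so the restriction of $\kappa_\omega\otimes\sigma$ to $H$ is strictly outer. By Theorem \ref{main} for $H$, some conjugate of $\kappa_\omega\otimes\sigma$ restricts to the given kernel.
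\end{proof}

\begin{example}
For a compact Lie group one has $\mathrm H^3(G,\T)\cong\mathrm H^4(BG,\Z)$ \cite{Wi}. This group is infinite cyclic if $G$ is the circle, or if $G$ is simple and simply connected. In these cases there is, up to conjugacy, exactly one strictly outer $G$-kernel for each integer level $k$. For $k\ge1$ it is the $k$-th tensor power of the kernel of level one.
\end{example}

\appendix

\section{A back-and-forth lemma}

The following is a standard argument from the circle of ideas around Effros' theorem \cite{Ef}. We include it because the space $\mathcal Z_\omega$ was not shown to be complete.

\begin{lemma}\label{baf}
Let a Polish group $\mathcal G$ act continuously on a metric space $\mathcal Z$, and let $z,z'\in\mathcal Z$ have dense orbits. Suppose that for every neighbourhood $\mathcal N$ of $1$ the closures of $\mathcal Nz$ and $\mathcal Nz'$ are neighbourhoods of $z$ and $z'$, respectively. Then $z$ and $z'$ lie in the same orbit.
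\end{lemma}

\begin{proof}
Fix a complete compatible metric on $\mathcal G$, and let $B_n(\gamma)$ be the open ball of radius $2^{-n}$ about $\gamma$. Let $O_n(\gamma)$ and $O'_n(\gamma)$ be the interiors of the closures of $B_n(\gamma)z$ and $B_n(\gamma)z'$. By hypothesis they contain $\gamma z$ and $\gamma z'$, respectively.

Put $\gamma_0:=1$. By density there is $\gamma_0'$ with $\gamma'_0z'\in O_0(\gamma_0)$. Suppose that $\gamma_n'z'\in O_n(\gamma_n)$. Then we can choose $\gamma_{n+1}\in B_n(\gamma_n)$ such that $\gamma_{n+1}z$ lies in $O'_n(\gamma_n')$ and within distance $2^{-n}$ of $\gamma_n'z'$. In turn we can choose $\gamma'_{n+1}\in B_n(\gamma_n')$ with $\gamma'_{n+1}z'\in O_{n+1}(\gamma_{n+1})$. Both sequences are Cauchy, and by continuity their limits satisfy $\gamma z=\gamma'z'$.
\end{proof}

\end{document}
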